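# The Hamilton–Tian conjecture for the Sasaki–Ricci flow, and compactness of manifolds with a spinor of bounded gradient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Sasaki–Ricci flow on any compact transversely Fano Sasakian manifold subconverges to a Sasaki–Ricci soliton that is smooth outside a set of codimension at least four. There is no restriction on the dimension or on the Reeb field. The proof rests on a compactness theorem with no pointwise hypothesis on the Riemannian curvature: noncollapsed manifolds carrying a unit spinor of bounded gradient converge away from a set of codimension four. This theorem also gives a short new proof of the Hamilton–Tian conjecture for Fano manifolds, and it applies to $SU(n)$-, $G_2$- and $\mathrm{Spin}(7)$-structures with bounded torsion.

## 1. Introduction

Let $(M^{2n+1},g,\xi,\eta,\Phi)$ be a compact connected Sasakian manifold. Write $\omega=\frac12d\eta$ for its transverse Kähler form and $\rho$ for its transverse Ricci form. We call $M$ *transversely Fano* if, after a $D$-homothety, $[\rho]=[\omega]$ in basic cohomology. The Sasaki–Ricci flow
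$$\partial_t\omega=\omega-\rho$$
of Smoczyk–Wang–Zhang [SWZ] then exists for all $t\ge0$. It preserves $\xi$, the transverse holomorphic structure and the volume.

The Ricci potential is the basic function $u$ with $\omega-\rho=\sqrt{-1}\partial\bar\partial u$ and $\int e^{-u}dV=1$. He [He, §§5–7] and Collins [Co] extended Perelman's estimates to this flow. With $R^T=\operatorname{tr}_\omega\rho$,
$$|u|+|\nabla u|+|R^T|+\operatorname{diam}(M,g(t))\le C\qquad(t\ge0).\tag{1.1}$$
Both authors present (1.1) as evidence for the conjecture of [SWZ] that the flow converges, in a suitable sense, to a Sasaki–Ricci soliton. This is the Sasakian Hamilton–Tian conjecture.

**Previous results.** For Fano manifolds, which correspond to regular Reeb fields, the conjecture was proved by Tian–Z. Zhang [TZ] in complex dimension at most three. It was proved in all dimensions by Chen–Wang [CW] and Bamler [Ba1], and again by Wang–Zhu [WZ]. For other Reeb fields, the known cases are:

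- dimension three, and nonnegative transverse bisectional curvature (He [He]);
- certain cases in which a Sasaki–Einstein metric is assumed to exist (Collins–Jacob [CJ]);
- quasi-regular structures of dimension at most seven with well-formed leaf space (Chang–Chang–Han–Lin–Wu [CCHLW]);
- dimension five without quasi-regularity, under a restriction on the singularities of the foliation (Chang–Han–Lin–Wu [CHLW], 2026).

The last two results use an $L^4$ bound on the Ricci curvature, which suffices only for $n\le3$.

**New results.** We prove the conjecture in general.

**Theorem A.** *Let $g(t)$ be the Sasaki–Ricci flow on a compact transversely Fano Sasakian manifold $M^{2n+1}$. Every sequence $t_i\to\infty$ has a subsequence along which $(M,g(t_i))$ converges in the Gromov–Hausdorff sense to a compact space $X=\mathcal R\sqcup\mathcal S$ with the following properties.*

1. *$\mathcal S$ is closed and has Minkowski dimension at most $2n-3$. It is empty if $n=1$.*
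2. *$\mathcal R$ is a connected smooth Sasakian manifold, and $X$ is its metric completion.*
3. *On $\mathcal R$, the tensors $(g,\xi,\eta,\Phi,u)(t_i)$ converge in the $C^\infty$ Cheeger–Gromov sense.*
4. *The limit is a shrinking Sasaki–Ricci soliton: on $\mathcal R$,*
$$\rho_\infty+\sqrt{-1}\partial\bar\partial u_\infty=\omega_\infty,\qquad \nabla^T_{\bar a}\nabla^T_{\bar b}u_\infty=0.$$

The set $\mathcal S$ can be nonempty even in the regular case [LTZ]. We do not address uniqueness of the limit or its algebraic structure.

Theorem A is deduced from a statement about static metrics. On a closed Riemannian $m$-manifold, the *harmonic radius* $r_h(x)$ is the supremum of those $r$ for which $B(x,r)$ carries harmonic coordinates with
$$\tfrac12\delta\le (g_{jk})\le2\delta,\qquad r^{1/2}\|\partial g\|_{L^{2m}}\le1.$$
It is positive, 1-Lipschitz, invariant under isometries, and at most the diameter.

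**Theorem B.** *Fix $m\ge3$ and $\Lambda,D,v>0$. Consider closed connected Riemannian $\mathrm{Spin}^c$ manifolds $(M^m,g)$, equipped with a unitary connection of curvature $F$ on the determinant line and a smooth spinor $\psi$, such that*
$$|\psi|=1,\quad|\nabla\psi|\le\Lambda,\quad|F|\le\Lambda^2,\quad\operatorname{diam}M\le D,\quad\operatorname{Vol}M\ge v.$$

1. *For $\varepsilon\in(0,1]$ and $r>0$, we have $\operatorname{Vol}\{r_h\le r\}\le C(m,\Lambda,D,v,\varepsilon)\,r^{4-\varepsilon}$.*
2. *Every sequence of such manifolds subconverges in the Gromov–Hausdorff sense to a compact space $X=\mathcal R\sqcup\mathcal S$. The set $\mathcal S$ is closed, has Minkowski dimension at most $m-4$, and is empty if $m=3$. The set $\mathcal R$ is a connected Riemannian manifold with metric completion $X$. On $\mathcal R$ the metrics converge in $C^\alpha_{loc}$ and weakly in $W^{1,q}_{loc}$, for all $\alpha<1$ and $q<\infty$.*

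The conclusion parallels the Cheeger–Naber theorem for bounded Ricci curvature [CN], but here the Ricci curvature need not be bounded on either side.

An $SU(n)$-, $G_2$- or $\mathrm{Spin}(7)$-structure determines a spin structure and a unit spinor whose gradient is controlled by the intrinsic torsion. Taking $F=0$ gives the following.

**Corollary C.** *The conclusions of Theorem B hold for $SU(n)$-, $G_2$- and $\mathrm{Spin}(7)$-structures with bounded intrinsic torsion, bounded diameter and volume bounded below. In particular, under these diameter and volume bounds, they hold for closed $G_2$-structures with scalar curvature bounded below.*

The last assertion uses Bryant's formula $R=-\frac12|\text{torsion}|^2$ [Br]. Earlier compactness theorems for such structures, for example in [DLS], assume bounds on the curvature and the injectivity radius.

**Method and credits.** The spinor exhibits the Ricci tensor as the divergence of a bounded tensor plus a bounded tensor. We show that this alone gives almost monotonicity of the entropy and an almost sharp gradient estimate for the heat flow (§2). Blow-up limits are therefore $\mathrm{RCD}(0,m)$ spaces, and an $\varepsilon$-regularity theorem holds (§3). Holonomy excludes singularities of codimension two (§4). The Ricci flow enters only in §5.

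Several ideas come from elsewhere:

- Integrating the Ricci term by parts against the Ricci potential appears in Tian–Q. Zhang [TZq].
- The use of pointed entropy follows [Ni], [HN] and [Ba2].
- Proving that blow-ups are RCD follows the strategy of [CMT] for Kato bounds.
- The interpolation arguments in Lemma 2.4 are those of Bakry–Ledoux and F.-Y. Wang.
- The blow-up argument for $r_h$ is Anderson's [An], and the slicing in §4 is in the spirit of [CCT].

## 2. Heat flow when the Ricci tensor is a divergence

Call a closed connected oriented manifold $(M^m,g)$ *$\lambda$-admissible* if there are smooth tensors $A,E$ with
$$R_{jk}=\nabla^aA_{ajk}+E_{jk},\qquad|A|\le\lambda,\quad|E|\le\lambda^2.$$
In that case $(M,r^{-2}g)$ is $r\lambda$-admissible.

**Lemma 2.1.** *The manifolds in Theorem B are $C(m)\Lambda$-admissible.*

*Proof.* In an orthonormal frame, the spinorial Ricci identity [Fr, §3.1] reads
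$$\sum_a e_a\cdot(\nabla_j\nabla_a-\nabla_a\nabla_j)\psi=-\tfrac12\mathrm{Ric}(e_j)\cdot\psi+\tfrac12(\iota_{e_j}F)\cdot\psi.$$
Take the real inner product with $e_k\cdot\psi$, and use $\operatorname{Re}\langle e_l\cdot\psi,e_k\cdot\psi\rangle=\delta_{lk}$. With $T_{bak}=\operatorname{Re}\langle e_a\cdot\nabla_b\psi,e_k\cdot\psi\rangle$, the Leibniz rule gives
$$R_{jk}=2\sum_a(\nabla_aT_{jak}-\nabla_jT_{aak})+O(|\nabla\psi|^2+|F|).\qquad\square$$

For the rest of this section $M$ is $\lambda$-admissible. Set $\tau=c\lambda^{-2}$, with $c=c(m)>0$ small. Constants $C$ depend only on $m$ unless stated otherwise.

Let $P_t=e^{t\Delta}$, with kernel $p_t$. For fixed $x$, put $\ell=\log p_t(x,\cdot)$ and $d\nu_t=p_t(x,\cdot)\,dV$. Define
$$I(t)=\int|\nabla\ell|^2d\nu_t,\qquad\mathcal N_x(t)=-\int\ell\,d\nu_t-\frac m2\log(4\pi et),\qquad V_tf=P_t(f^2)-(P_tf)^2.$$
For any 2-tensor $Q$, integration by parts gives
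$$\Big|\int\langle\mathrm{Ric},Q\rangle d\nu_t\Big|\le\int\big(\lambda|\nabla Q|+\lambda|Q||\nabla\ell|+\lambda^2|Q|\big)d\nu_t.\tag{2.1}$$

**Lemma 2.2.** *For $0<s\le t\le\tau$,*
$$I(t)\le\frac m{2t}(1+C\lambda\sqrt t),\qquad\mathcal N_x(t)\le\mathcal N_x(s)+C\lambda\sqrt t,\qquad\mathcal N_x(t)\le C\lambda\sqrt t.$$

*Proof.* Let $H=\int|\nabla^2\ell|^2d\nu_t$. Bochner's formula gives
$$I'=-2H-2\int\mathrm{Ric}(\nabla\ell,\nabla\ell)\,d\nu_t.$$
Since $I=-\int\Delta\ell\,d\nu_t$, we have $I^2\le mH$. Also
$$\int|\nabla\ell|^4d\nu_t=-\int\big(|\nabla\ell|^2\Delta\ell+2\nabla^2\ell(\nabla\ell,\nabla\ell)\big)d\nu_t,$$
so $\int|\nabla\ell|^4d\nu_t\le CH$ by Cauchy–Schwarz.

Thus (2.1), with $Q=d\ell\otimes d\ell$, bounds the Ricci integral by $C\lambda\sqrt{HI}+\lambda^2I$. For any fixed $\epsilon\in(0,\frac12]$ we get
$$I'\le-\frac{2(1-\epsilon)}mI^2+\frac{C\lambda^2}\epsilon I.$$
This is a linear differential inequality for $1/I$. It integrates to
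$$\frac1{I(t)}\ge\frac{2(1-\epsilon)}m\,t\,e^{-C\lambda^2t/\epsilon}.$$
Choosing $\epsilon=\lambda\sqrt t$ proves the first claim. The other two follow from $\mathcal N_x'=I-m/2t$ and the standard short-time limit $\mathcal N_x(0+)=0$. $\square$

**Lemma 2.3.** *For $t\le\tau$ and every Lipschitz function $f$,*
$$|\nabla P_tf|^2\le\gamma(t)\,P_t|\nabla f|^2,\qquad\text{where }\gamma(t)=1+C\lambda\sqrt t\le2.$$

*Proof.* We may assume that $f$ is smooth. View symmetric 2-tensors as endomorphisms, and solve
$$\partial_th=\Delta h-\mathrm{Ric}\circ h-h\circ\mathrm{Ric},\qquad h(0)=\mathrm{Id}.$$
Then $k=h-\mathrm{Id}$ satisfies
$$(\partial_t-\Delta)|k|^2=-2|\nabla k|^2-4\langle\mathrm{Ric},k+k^2\rangle.$$
Suppose $K:=\sup_{M\times[0,t]}|k|\le1$. For $s<t'\le t$, inequality (2.1) and Lemma 2.2 give
$$\frac d{ds}P_{t'-s}|k(s)|^2(x)\le\int\big(-2|\nabla k|^2+12\lambda|\nabla k|+8\lambda K|\nabla\ell|+8\lambda^2\big)d\nu_{t'-s}\le C\lambda^2+\frac{C\lambda K}{\sqrt{t'-s}}.$$
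Integrating gives $K^2\le C\lambda^2t+C\lambda\sqrt t\,K$, so $K\le C\lambda\sqrt t$. If $c$ is small, continuity shows that this bound holds for all $t\le\tau$.

Now consider the symmetric endomorphism of $TM\oplus\mathbb R$ given by
$$W=\begin{pmatrix}h&\nabla P_tf\\ dP_tf&P_t|\nabla f|^2\end{pmatrix}.$$
Since $(\partial_t-\Delta)\nabla P_tf=-\mathrm{Ric}(\nabla P_tf)$, it solves
$$\partial_tW=\Delta W-(\mathrm{Ric}\oplus0)W-W(\mathrm{Ric}\oplus0).$$
At $t=0$ its quadratic form is $(X,a)\mapsto|X+a\nabla f|^2\ge0$. The quadratic form of the reaction term vanishes on null vectors of $W$. Hamilton's maximum principle therefore gives $W\ge0$ for all $t$. Hence $(dP_tf(X))^2\le h(X,X)\,P_t|\nabla f|^2$ for every $X$, which proves the lemma. $\square$

**Lemma 2.4.** *For $t\le\tau$,*
$$\frac{2t}{\gamma(t)}|\nabla P_tf|^2\le V_tf\le2t\gamma(t)\,P_t|\nabla f|^2,\tag{2.2}$$
$$p_{2t}(x,y)\ge(4\pi et)^{-m/2}\exp\Big(-\mathcal N_x(t)-\frac{d(x,y)^2}{2t}\Big).\tag{2.3}$$

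*Proof.* For (2.2), apply Lemma 2.3 in the identity $V_tf=2\int_0^tP_s|\nabla P_{t-s}f|^2ds$.

For (2.3), let $f>0$ and let $\sigma:[0,t]\to M$ be a minimizing geodesic from $y$ to $x$. Write $d=d(x,y)$ and $e(s)=P_s|\nabla\log P_{t-s}f|^2(\sigma(s))$. Lemma 2.3 gives
$$\frac d{ds}P_s(\log P_{t-s}f)(\sigma(s))\le-e(s)+\sqrt{2e(s)}\,\frac dt\le\frac{d^2}{2t^2}.$$
Hence $P_t(\log f)(x)\le\log P_tf(y)+d^2/2t$. Take $f=p_t(x,\cdot)$. $\square$

Integrating (2.3) in $y$ gives, for all $r>0$ and $t\le\tau$,
$$\operatorname{Vol}B(x,r)\le(4\pi et)^{m/2}\exp\big(\mathcal N_x(t)+r^2/2t\big).\tag{2.4}$$

Let $\mathcal M(\lambda,\kappa)$ be the class of $\lambda$-admissible $m$-manifolds with $\mathcal N_x(t)\ge-\kappa$ for all $x$ and all $t\le\tau$. The rescaling $g\mapsto r^{-2}g$ maps it to $\mathcal M(r\lambda,\kappa)$.

Take $r=2D$ and $t=\tau$ in (2.4), and use Lemma 2.2. This shows that **the manifolds of Theorem B lie in a single class $\mathcal M(\lambda,\kappa)$ and have uniformly bounded volume.**

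**Lemma 2.5.** *Let $M\in\mathcal M(\lambda,\kappa)$, let $t,r^2\le\tau/5$, and write $d=d(x,y)$. With constants depending only on $m$ and $\kappa$,*
$$C^{-1}t^{-m/2}e^{-d^2/t}\le p_t(x,y)\le Ct^{-m/2}e^{-d^2/5t},\qquad\int e^{d^2/20t}d\nu_t\le C,$$
$$\sqrt t\,|\nabla p_t|+t|\partial_tp_t|+t^2|\partial_t^2p_t|\le Ct^{-m/2},\qquad C^{-1}r^m\le\operatorname{Vol}B(x,r)\le Cr^m.$$

*Proof.* The lower kernel bound and the upper volume bound follow from (2.3), (2.4) and Lemma 2.2.

For $t\le\tau$, the $\nu_t$-mean of $\ell$ is at most $\kappa-\frac m2\log t$. By (2.2), its variance is at most $4tI(t)\le C$. Chebyshev's inequality gives $K=K(m,\kappa)$ such that
$$\nu_t\{p_t(x,\cdot)>Kt^{-m/2}\}\le2^{-m/2-1}.$$
Let $S=\sup_{t\le\tau}t^{m/2}\sup p_t$, which is finite because $M$ is closed. Split the integral $p_{2t}(x,y)=\int p_t(x,z)p_t(z,y)\,dV(z)$ over this set and its complement. This gives $S\le2^{m/2}K+S/2$.

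So $p_t\le Ct^{-m/2}$ for $t\le\tau$. On any manifold, such an on-diagonal bound implies the stated Gaussian upper bound [Gr, Theorem 1.1]. Combining that bound with (2.4) at time $5t$ gives the exponential moment bound.

The moment bound puts half the mass of $\nu_t$ in $B(x,C\sqrt t)$, which gives the lower volume bound. The gradient bound follows from (2.2) applied to $p_{t/2}(\cdot,y)$. The time derivatives are bounded using the eigenfunction expansion and the on-diagonal bound. $\square$

**Lemma 2.6.** *Suppose $\lambda\le\frac12$, $t\le\tau$, and $f$ is $L$-Lipschitz. For $0<s<t$ put $\Psi(s)=P_s\big((P_{t-s}f)^2\big)$. Then $\Psi'(s)=2P_s|\nabla P_{t-s}f|^2$ and*
$$\Psi''(s)\ge4(1-\lambda)P_s|\nabla^2P_{t-s}f|^2-C\lambda L^2(1+s^{-1/2}).$$

*Proof.* With $w=P_{t-s}f$, Bochner's formula gives $\Psi''=4P_s\big(|\nabla^2w|^2+\mathrm{Ric}(\nabla w,\nabla w)\big)$. Apply (2.1) with $Q=dw\otimes dw$. Then use $|\nabla Q|\le|\nabla^2w|^2+|\nabla w|^2$, $|\nabla w|^2\le2L^2$ and $I(s)\le C/s$. $\square$

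## 3. Blow-up limits and $\varepsilon$-regularity

A *blow-up sequence* is a pointed sequence $(M_i,g_i,x_i)$ with $M_i\in\mathcal M(\lambda_i,\kappa)$ and $\lambda_i\to0$. By Lemma 2.5, a subsequence converges in the pointed measured Gromov–Hausdorff sense to a *blow-up limit* $(Y,d,\mu)$. This is a proper geodesic space with $C^{-1}r^m\le\mu(B(y,r))\le Cr^m$ for all $y$ and $r$.

By Lemma 2.5 and Arzelà–Ascoli, we may also assume that the heat kernels and their first time derivatives converge locally uniformly. The tail bounds show that the limit kernel $p_t$ defines a strongly continuous symmetric Markov semigroup $P_t$ with $P_t1=1$. They also show that the entropies converge. Finally, $P_tf_i\to P_tf$ locally uniformly whenever $f_i\to f$ locally uniformly with uniform polynomial growth.

We use the following results on $\mathrm{RCD}$ spaces.

**(R1)** [EKS, Theorem 7]. Let a proper geodesic metric measure space have full support, polynomial volume growth and quadratic Cheeger energy. Suppose that every $f\in W^{1,2}$ with $|\nabla f|\le1$ has a 1-Lipschitz representative. Suppose also that its heat flow satisfies
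$$|\nabla P_tf|^2+\frac{2t}m(\Delta P_tf)^2\le P_t|\nabla f|^2\qquad(f\in W^{1,2},\ t>0).\tag{3.1}$$
Then the space is $\mathrm{RCD}(0,m)$.

**(R2)** [BGHZ]. An $\mathrm{RCD}(0,m)$ space with $\mu\ll\mathcal H^m$ has $\mu=\theta\mathcal H^m$ for a constant $\theta>0$.

**(R3)** [DG]. In such a space every tangent cone is a metric cone. The set of points at which no tangent cone splits off $\mathbb R^{k+1}$ has Hausdorff dimension at most $k$.

We also use the Bishop–Gromov inequality and the splitting theorem [Gi].

**Proposition 3.1.** *Every blow-up limit is an $\mathrm{RCD}(0,m)$ space with heat kernel $p_t$, and $\mu=\theta\mathcal H^m$ for a constant $\theta>0$.*

*Proof.* Write $\operatorname{lip}f(y)=\lim_{r\to0}\operatorname{Lip}(f|_{B(y,r)})$. The Cheeger energy $\mathrm{Ch}(f)=\int|\nabla f|^2d\mu$ is the $L^2$-relaxation of $\int(\operatorname{lip}f)^2d\mu$, and compactly supported Lipschitz functions suffice in the relaxation. The Dirichlet form of $P_t$ is
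$$\mathcal E(f)=\lim_{t\to0}\frac1{2t}\int V_tf\,d\mu=\sup_{t>0}\frac1{2t}\int V_tf\,d\mu.$$

*Step 1: $\mathcal E=\mathrm{Ch}$.* Integrate the left inequality in (2.2) along short geodesics and pass to the limit. This gives
$$(\operatorname{lip}P_tf)^2\le V_tf/2t.\tag{3.2}$$
It holds first for $f\in C_c(Y)$, and then for $f\in L^2$ because the kernel is bounded. Hence $\mathrm{Ch}(P_tf)\le\mathcal E(f)$. Letting $t\to0$ gives $\mathrm{Ch}\le\mathcal E$.

By McShane extension, a Lipschitz function $f$ on $Y$ is a limit of functions on $M_i$ with the same Lipschitz bound. So the right inequality in (2.2) gives $V_tf\le2t\operatorname{Lip}(f)^2$.

Replace $f$ by a McShane extension of $f|_{B(y,r)}$. By the tail bound this changes $V_tf(y)$ by $o(t)$. Therefore
$$\limsup_{t\to0}V_tf(y)/2t\le\operatorname{lip}f(y)^2.$$
If $f$ has compact support, the same bounds give an integrable majorant for $V_tf/2t$, $t\le1$. Thus $\mathcal E(f)\le\int(\operatorname{lip}f)^2d\mu$, and lower semicontinuity gives $\mathcal E\le\mathrm{Ch}$.

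So $\mathrm{Ch}$ is quadratic and $P_t$ is its heat flow.

*Step 2: proof of (3.1).* Let $f$ be Lipschitz with compact support. Approximate it by uniformly Lipschitz functions $f_i$ with uniformly bounded supports. By Jensen's inequality,
$$P_s|\nabla^2P_{t-s}f_i|^2\ge\tfrac1m(\Delta P_tf_i)^2.$$
Since $\Delta P_tf_i=\partial_tP_tf_i$ converges, Lemma 2.6 shows that on $Y$ the function
$$s\mapsto P_s\big((P_{t-s}f)^2\big)-\frac{2s^2}m(\Delta P_tf)^2$$
is convex on $(0,t)$.

Integrate it against a nonnegative $\phi\in C_c(Y)$. The first term then has derivative $2\int P_s\phi\,|\nabla P_{t-s}f|^2d\mu$, which is continuous on $[0,t]$. Comparing derivatives at the two endpoints gives (3.1). By density it holds on all of $W^{1,2}$.

*Step 3.* Suppose $f\in W^{1,2}$ and $|\nabla f|\le1$. By (3.1),
$$V_tf=2\int_0^tP_s|\nabla P_{t-s}f|^2ds\le2t.$$
By (3.2), $P_tf$ is 1-Lipschitz. Letting $t\to0$, we see that $f$ has a 1-Lipschitz representative.

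Now (R1) applies. So does (R2), since $\mu$ is Ahlfors $m$-regular. $\square$

**Lemma 3.2.** *If a blow-up sequence converges to the metric space $\mathbb R^m$, then $\mathcal N_{x_i}(1)\to0$.*

*Proof.* Pass to a subsequence with $x_i\to0$ and limit measure $\theta\,dy$. The limit kernel is $\theta^{-1}$ times the Gaussian, so $\mathcal N_{x_i}(1)\to\log\theta$. Lemma 2.2 gives $\theta\le1$. It suffices to show that $\theta$ is an integer.

Choose uniformly Lipschitz maps $f_i:M_i\to\mathbb R^m$ converging to the identity. For $e\in\mathbb R^m$ and $0<s<3$,
$$\Psi_i(s):=P_s\big((P_{3-s}(e\cdot f_i))^2\big)(x_i)\longrightarrow2s|e|^2.$$
By Lemma 2.6, $\Psi_i''\ge-o(1)$ locally uniformly in $s$. Hence $\Psi_i'\to2|e|^2$ uniformly on $[1,2]$, and $\int_1^2\Psi_i''\,ds\to0$.

Using Lemma 2.6 again, we can choose $s_i\in[1,2]$ so that $b_i=P_{3-s_i}f_i$ and $\nu_i=p_{s_i}(x_i,\cdot)dV$ satisfy
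$$\int|\nabla^2b_i|^2d\nu_i\to0,\qquad\int\langle\nabla b_i^j,\nabla b_i^k\rangle d\nu_i\to\delta^{jk}.$$
The maps $b_i$ are uniformly Lipschitz and converge to the identity.

The right inequality in (2.2) is a uniform Poincaré inequality for $\nu_i$. So the Gram matrix of $db_i$ tends to the identity in $L^2(\nu_i)$, and the variance of the Jacobian $\det db_i$ tends to zero. Along a subsequence, $\det db_i$ therefore tends to a constant $\pm1$ in $L^2(\nu_i)$. By the lower kernel bound, the same holds in $L^2(B(x_i,3))$.

Take $\phi\in C_c^\infty(B_1(0))$ with $\int\phi\,dy=1$. For large $i$, the integral
$$\int_{B(x_i,3)}\phi(b_i)\det db_i\,dV$$
is the degree of $b_i|_{B(x_i,3)}$ over $B_1(0)$. These integers converge to $\pm\theta$. $\square$

### Convergence where the harmonic radius is bounded below

In harmonic coordinates, $g^{ab}\partial_a\partial_bg_{jk}=-2R_{jk}+O(|\partial g|^2)$. For an admissible metric this becomes
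$$\partial_a\big(g^{ab}\partial_bg_{jk}+2A^a{}_{jk}\big)=O(|\partial g|^2+\lambda^2).\tag{3.3}$$
Where $r_h$ is bounded below, the coefficients are bounded in $C^{1/2}$. The right side is bounded in $L^m$, hence locally in $W^{-1,q}$ for every $q<\infty$. Interior estimates then bound $g_{jk}$ in $W^{1,q}_{loc}$ for every $q<\infty$.

Along a convergent sequence we may assume that the 1-Lipschitz functions $r_h$ converge to a function $r_\infty$ with values in $[0,\infty]$. Put
$$\mathcal R=\{r_\infty>0\},\qquad\mathcal S=\{r_\infty=0\}.$$
By the usual gluing of harmonic charts [AC], $\mathcal R$ is a Riemannian manifold whose metric $g_\infty$ locally induces $d$. There are embeddings $\Theta_i$ of an exhaustion of $\mathcal R$ into $M_i$, compatible with the Gromov–Hausdorff convergence. They satisfy $\Theta_i^*g_i\to g_\infty$ in $C^\alpha_{loc}$ and weakly in $W^{1,q}_{loc}$.

If $\lambda_i\to0$, the convergence is *strong* in $W^{1,q}_{loc}$. Indeed, test (3.3) against $\chi^2(g_i-g_\infty)_{jk}$, where $\chi$ is a cutoff. Since $g_i\to g_\infty$ and $A_i\to0$ uniformly, we get strong $W^{1,2}_{loc}$ convergence, and interpolation gives the rest. The limit solves $\mathrm{Ric}=0$ weakly in harmonic coordinates, so it is smooth and Ricci-flat.

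**Proposition 3.3.** *There is $\epsilon=\epsilon(m,\kappa)>0$ with the following property. If $M\in\mathcal M(\lambda,\kappa)$, $\lambda r\le\epsilon$, and $(M,r^{-2}g,x)$ is $\epsilon$-close to $\mathbb R^m$ in the pointed Gromov–Hausdorff sense, then $r_h(x)\ge\epsilon r$.*

*Proof.* Otherwise there is a blow-up sequence converging to $\mathbb R^m$ with $r_h(x_i)\to0$. Let $z_i$ minimize $r_h(z)/(1-d(z,x_i))$ on $B(x_i,1)$. Put $r_i=r_h(z_i)$ and $\delta_i=1-d(z_i,x_i)$. Then $\delta_i/r_i\to\infty$, and $r_h\ge r_i/2$ on $B(z_i,\delta_i/2)$.

So $(M_i,r_i^{-2}g_i,z_i)$ subconverges, strongly in $W^{1,q}_{loc}$, to a complete smooth Ricci-flat manifold $(N,z)$. Lemma 3.2, applied with base points $z_i$, gives $\mathcal N_{z_i}(1)\to0$. Lemma 2.2 then gives $\mathcal N_{z_i}(r_i^2)\to0$. By Proposition 3.1, the heat kernel $p=p_1(z,\cdot)$ of $N$ has $\mathcal N_z(1)=0$.

Let $d=d(z,\cdot)$ and $G=(4\pi)^{-m/2}e^{-d^2/4}$. The Cheeger–Yau comparison theorem [CY] gives $p\ge G$. Laplacian comparison gives $\int d^2p\,dV\le2m$. Therefore both terms on the right of
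$$0=\mathcal N_z(1)=-\int p\log\frac pG\,dV+\Big(\frac14\int d^2p\,dV-\frac m2\Big)$$
are nonpositive. It follows that $p=G$, so $\int_NG\,dV=1$. Rigidity in the Bishop–Gromov inequality gives $N=\mathbb R^m$.

The harmonic radius is lower semicontinuous under strong $W^{1,q}$ convergence [AC, §1]. So the rescaled harmonic radius at $z_i$ tends to infinity. But it equals $1$, a contradiction. $\square$

In particular, any point of a limit space that has a Euclidean tangent cone lies in $\mathcal R$.

## 4. Codimension four: proof of Theorem B

Fix $\kappa$. Let $\mathcal Y$ be the class of limits of blow-up sequences that carry unit $\mathrm{Spin}^c$ spinors with $|\nabla\psi_i|\le\lambda_i$ and $|F_i|\le\lambda_i^2$. By a diagonal argument, $\mathcal Y$ is closed under taking tangent cones.

**Proposition 4.1.** *If $Y=\mathbb R^k\times C(Z)$ belongs to $\mathcal Y$ and $k\ge m-3$, then $Y=\mathbb R^m$.*

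*Proof.* We use descending induction on $k$. The case $k=m$ holds because $Y$ has Hausdorff dimension $m$.

Let $k<m$, and let $M_i\to Y$ with $x_i$ converging to the vertex. Away from the axis $\mathbb R^k\times\{o\}$, tangent cones split off $\mathbb R^{k+1}$, so they are Euclidean by induction. Hence the complement of the axis lies in $\mathcal R$. It follows that $Z$ is a closed smooth manifold of dimension $m-k-1$ whose cone is Ricci-flat.

If $Z$ is disconnected, then $C(Z)$ contains a line, and the splitting theorem reduces us to the case $k+1$. So assume that $Z$ is connected.

*Case $k=m-1$.* Here $Y$ is a half-space of $\mathbb R^m$. Choose continuous maps $f_i:M_i\to\mathbb R^m$ converging to the inclusion. For large $i$, the degree of $f_i|_{B(x_i,3)}$ is defined and constant over $B_1(0)$.

This degree is zero over a point outside $Y$. Over an interior point $w$ of $Y$, all preimages lie in the $\Theta_i$-image of a small ball about $w$. On that ball $f_i\circ\Theta_i$ is uniformly close to the identity, so the degree is $\pm1$. This is a contradiction.

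*Case $k=m-2$.* Here $Z$ is a circle, and its length $\beta$ is at most $2\pi$ by Bishop–Gromov. Let $y$ be the projection to $\mathbb R^{m-2}$, let $r$ be the distance to the axis, and put $U=\{|y|<3,\ \frac12<r<3\}$.

Choose smooth, uniformly Lipschitz maps $(y_i,r_i):M_i\to\mathbb R^{m-2}\times\mathbb R$ that converge to $(y,r)$ and equal $(y,r)\circ\Theta_i^{-1}$ on $\Theta_i(U)$. They are obtained by smoothing Lipschitz approximations and patching with a fixed cutoff supported off the axis.

Let $i$ be large, let $w$ be a regular value of $y_i$ with $|w|<1$, and let $1<s<2$. Then
$$\Sigma_i=\{y_i=w,\ r_i\le s\}\cap B(x_i,10)$$
is a compact oriented surface. Its boundary is the $\Theta_i$-image of the circle $\{y=w,\ r=s\}$.

By the coarea formula, Fubini's theorem and strong $W^{1,q}$ convergence, we can choose $(w,s)=(w_i,s_i)$ so that:

- $\operatorname{Area}(\Sigma_i)\le C$;
- the difference of the Levi-Civita connections of $\Theta_i^*g_i$ and $g_\infty$ tends to zero in $L^1$ on the circle.

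By the second property, the Riemannian holonomy around $\partial\Sigma_i$ tends to a rotation through $\pm\beta$ in a 2-plane. By the first, the holonomy $\exp(\pm\int_{\Sigma_i}F_i)$ of the determinant line tends to $1$. So, in suitable frames, the spinor holonomy subconverges to
$$\pm\big(\cos\tfrac\beta2+\sin\tfrac\beta2\;e_1\cdot e_2\big),$$
whose eigenvalues lie in $\{\pm e^{\pm\sqrt{-1}\beta/2}\}$.

The loops have bounded length and $|\nabla\psi_i|\to0$, so this limit fixes a unit spinor. Hence $\beta=2\pi$.

*Case $k=m-3$.* Here $Z$ is a closed surface of curvature $1$. It is orientable, because the product of $Z$ with an $(m-2)$-ball embeds as an open subset of the oriented manifold $M_i$. So $Z$ is the unit sphere. $\square$

By (R3) and Propositions 3.3 and 4.1, the set $\mathcal S$ of any $Y\in\mathcal Y$ has Hausdorff dimension at most $m-4$. It is empty if $m=3$.

**Proof of Theorem B(1).** Suppose $m=3$. If $r_h(x_i)\to0$ along some sequence, rescaling distances by $r_h(x_i)^{-1/2}$ would produce a limit in $\mathcal Y$ with $\mathcal S\ne\emptyset$. So $r_h$ has a uniform positive lower bound, and the claim follows.

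Now let $m\ge4$ and $s=m-4+\varepsilon$. We claim that there is $\delta>0$ with the following property. Whenever $\lambda R\le\delta$, the set $\{r_h\le\delta R\}\cap B(x,R)$ is covered by finitely many balls of radii $R_j\ge\delta R$ with
$$\sum R_j^s\le\tfrac12R^s.$$

If not, take counterexamples with $\delta_i\to0$, rescale so that $R=1$, and pass to a limit $(Y,y)\in\mathcal Y$. The compact set $\mathcal S\cap\overline B(y,1)$ is $\mathcal H^s$-null. It is therefore covered by finitely many open balls with $\sum R_j^s\le\frac12$. For large $i$, the corresponding balls in $M_i$ cover $\{r_h\le\delta_i\}\cap B(x_i,1)$ and have $R_j\ge\delta_i$. This contradiction proves the claim.

It suffices to treat small $r$. Cover $M$ by a bounded number of balls of radius $\delta/\lambda$. Repeatedly replace each ball of radius $R\ge r/\delta$ by the balls supplied by the claim. At every stage the balls cover $\{r_h\le r\}$, and $\sum R_j^s$ does not increase.

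Each replacement multiplies radii by at most $2^{-1/s}$, so the process stops, with all radii in $[r,r/\delta)$. Thus
$$\{r_h\le r\}\text{ is covered by at most }Cr^{-s}\text{ balls of radius }r/\delta.\tag{4.1}$$
By Lemma 2.5, its volume is at most $Cr^{m-s}=Cr^{4-\varepsilon}$. $\square$

**Proof of Theorem B(2).** By Lemma 2.5, a subsequence converges to a compact Ahlfors regular space $(X,d,\mu)$, and the heat kernels converge for $t\le\tau/5$. Define $\mathcal R$ and $\mathcal S$ as in §3, where the convergence on $\mathcal R$ was established.

The covering (4.1) passes to the limit, so $\mathcal S$ has Minkowski dimension at most $m-4$. In particular $\mu(\mathcal S)=0$ and $\mathcal R$ is dense.

It remains to show that the length metric $d_{\mathcal R}$ of $(\mathcal R,g_\infty)$ equals $d$. Clearly $d\le d_{\mathcal R}$. Fix $x_0\in\mathcal R$ and set
$$f=\min\{d_{\mathcal R}(x_0,\cdot),2D\},\qquad\chi_r=\min\{1,(r_\infty/r-1)_+\}.$$
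The function $\chi_r$ has compact support in $\mathcal R$. Part (1), with $\varepsilon=1$, gives $\int|\nabla\chi_r|^2\le Cr$.

Transplant $\chi_rf$ to a function $f_i$ on $M_i$ using $\Theta_i$. Lemmas 2.3 and 2.5 give
$$\|\nabla P_tf_i\|_\infty\le\sqrt{\gamma(t)}\,\big(1+Ct^{-m/4}r^{1/2}\big)+o(1).$$
Let $i\to\infty$ and then $r\to0$. This shows that $P_tf$ is $\sqrt{\gamma(t)}$-Lipschitz for $d$.

As $t\to0$, we have $\gamma(t)\to1$ and $P_tf\to f$ pointwise on $\mathcal R$. So $f$ is 1-Lipschitz for $d$, and therefore $d_{\mathcal R}\le d$. In particular $\mathcal R$ is connected. $\square$

## 5. The Sasaki–Ricci flow: proof of Theorem A

From now on $t$ is the flow time and $m=2n+1$. Constants may depend on the initial structure. On basic functions write $\Box=g^{a\bar b}\partial_a\partial_{\bar b}=\frac12\Delta$, so that $\Box u=n-R^T$.

### 5.1. The spinor

Let $\mathcal D=\ker\eta$. The splitting $TM=\mathcal D\oplus\mathbb R\xi$, together with $g$ and $\Phi$, is a $U(n)$-structure. Its canonical $\mathrm{Spin}^c$ structure has spinor bundle $\Lambda^{0,*}\mathcal D^*$ and determinant line $\det_{\mathbb C}\mathcal D$. Let $\psi=1\in\Lambda^{0,0}$.

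Extend the transverse Levi-Civita connection to a $U(n)$-connection $\nabla'$ on $TM$ by declaring $\xi$ parallel. It induces a connection of curvature $-\sqrt{-1}\rho$ on $\det_{\mathbb C}\mathcal D$. The spinor $\psi$ is parallel for this pair of connections.

We make two changes.

- Replace $\nabla'$ by the Levi-Civita connection. The difference is a universal algebraic expression in $g,\xi,\eta,\Phi$.
- Add $-\sqrt{-1}\,d^cu$ to the determinant connection, where $dd^c=\sqrt{-1}\partial\bar\partial$.

For the resulting connections,
$$F=-\sqrt{-1}\,\omega,\qquad|\nabla\psi|\le C(n)(1+|\nabla u|).$$
By (1.1) and constancy of the volume, **Theorem B applies uniformly to all the metrics $g(t)$.** It remains to prove smooth convergence and the soliton equation.

### 5.2. The harmonic radius controls the curvature

We use Y. Wang's parabolic version of Savin's small perturbation theorem. Write $Q_r=B_r\times(-r^2,0]$.

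**(W)** [Wa, Theorem 1.1]. Let $\mathcal F$ be a continuous nondecreasing function on real symmetric matrices. Suppose $\mathcal F(0)=0$, and that $\mathcal F$ is smooth and uniformly elliptic near $0$. For small $\delta>0$ and $\alpha\in(0,1)$, there are $\mu_0,C_0>0$ with the following property. Every viscosity solution of $\partial_s\varphi=\mathcal F(D^2\varphi)$ on $Q_1$ with $|\varphi|\le\mu_0$ satisfies
$$\|\varphi\|_{C^2(Q_{1/2})}\le\delta,\qquad\|\varphi\|_{C^{2,\alpha}(Q_{1/2})}\le C_0.$$

**Proposition 5.1.** *For $t\ge1$ and $k\ge0$, we have $|(\nabla^T)^k\mathrm{Rm}^T|(x,t)\le C_k\,r_h(x,t)^{-2-k}$.*

*Proof.* Suppose not. Then there are points $(x_i,t_i)$ and scales $r_i$ with
$$r_i/r_h(x_i,t_i)\to0,\qquad r_i^{2+k}|(\nabla^T)^k\mathrm{Rm}^T|(x_i,t_i)\to\infty.\tag{5.1}$$
Since the diameter is bounded, $r_i\to0$.

*Step 1: $C^{1,\alpha}$ convergence at time $t_i$.* Let $\hat g_i=r_i^{-2}g(t_i)$. In linearly normalized harmonic coordinates centered at $x_i$, we have $\hat g_i\to\delta$ in $W^{1,q}_{loc}(\mathbb R^m)$ for every $q<\infty$. This follows from the definition of $r_h$ and from (3.3).

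Put $u_i=u(\cdot,t_i)-u(x_i,t_i)$. By (1.1), $|\hat\nabla u_i|\le Cr_i$ and $|\hat\Delta u_i|\le Cr_i^2$. Hence $u_i\to0$ in $W^{2,q}_{loc}$.

We have $\mathrm{Ric}=\mathrm{Ric}^T-2g^T+2n\,\eta\otimes\eta$. The transverse Hessian of a basic function is the restriction of its Hessian to $\mathcal D$. Therefore
$$|\mathrm{Ric}(\hat g_i)|\le Cr_i^2+C|\hat\nabla^2u_i|\longrightarrow0\quad\text{in }L^q_{loc}.$$
The Ricci equation in harmonic coordinates now gives $\hat g_i\to\delta$ in $W^{2,q}_{loc}$, and hence in $C^{1,\alpha}_{loc}$.

The unit field $\hat\xi=r_i\xi$ and the tensor $\Phi$ satisfy
$$\hat\nabla\hat\xi=r_i\Phi,\qquad(\hat\nabla_X\Phi)X'=r_i\big(\hat g_i(\hat\xi,X')X-\hat g_i(X,X')\hat\xi\big).$$
So they subconverge in $C^{1,\alpha}_{loc}$ to constant tensors. After a rotation, the limits are the standard ones on $\mathbb R\times\mathbb C^n$.

Normalize the linear coordinates $z$ so that the flat form is $\omega_E=\sqrt{-1}\partial\bar\partial|z|^2$. The ball $B_5\subset\{0\}\times\mathbb C^n$ is transverse to $\xi$. It therefore inherits a smooth Kähler structure $(\omega_i,J_i)$, and these structures converge to the flat one in $C^{1,\alpha}$.

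*Step 2: holomorphic coordinates.* For large $i$, we have $\sqrt{-1}\partial\bar\partial|z|^2\ge\frac12\omega_i$ with respect to $J_i$. So $(B_5,J_i)$ is Stein, and
$$\mathrm{Ric}(\omega_i)+\sqrt{-1}\partial\bar\partial(u_i+|z|^2)\ge\tfrac12\omega_i.$$
Apply Hörmander's $L^2$ estimate [De, Ch. VIII, §6] with the bounded weight $u_i+|z|^2$. It gives functions $w_i^a$ with $\bar\partial_{J_i}w_i^a=\bar\partial_{J_i}z^a$ and $\|w_i^a\|_{L^2}\to0$.

Since $\Delta_{\omega_i}w_i^a=\Delta_{\omega_i}z^a\to0$ in $C^\alpha$, we get $w_i^a\to0$ in $C^{2,\alpha}_{loc}$. Thus $z-w_i$ is a holomorphic chart whose image contains $B_3$. In this chart $\omega_i\to\omega_E$ in $C^{1,\alpha}$.

The local $\partial\bar\partial$-lemma, with its interior estimates, now gives
$$\omega_i=\omega_E+\sqrt{-1}\partial\bar\partial\varphi_i^0\quad\text{on }B_2,\qquad\varphi_i^0\to0\text{ uniformly}.$$

*Step 3: the parabolic equation.* The Sasaki–Ricci flow restricts to the normalized Kähler–Ricci flow on this transversal, with fixed complex structure. For $s\in[-1,0]$ put
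$$\tilde\omega_i(s)=r_i^{-2}(1-r_i^2s)\,\omega\big(t_i-\log(1-r_i^2s)\big).$$
Then $\partial_s\tilde\omega_i=-\mathrm{Ric}(\tilde\omega_i)$ and $\tilde\omega_i(0)=\omega_i$.

The $s$-derivative of $\log(\tilde\omega_i^n/\omega_E^n)$ is minus the scalar curvature, which is $O(r_i^2)$ by (1.1). So this logarithm tends to zero uniformly on $B_2\times[-1,0]$. Define
$$\varphi_i(s)=\varphi_i^0+\int_0^s\log\frac{\tilde\omega_i(s')^n}{\omega_E^n}\,ds'.$$
Then $\tilde\omega_i=\omega_E+\sqrt{-1}\partial\bar\partial\varphi_i$, and
$$\partial_s\varphi_i=\log\det\big(\delta_{ab}+(\varphi_i)_{a\bar b}\big),\qquad\sup\big(|\varphi_i|+|\partial_s\varphi_i|\big)\to0.$$

Let $\mu_1,\dots,\mu_n$ be the eigenvalues of $(\varphi_{a\bar b})$, and set
$$\mathcal F(D^2\varphi)=\log\max\Big\{\tfrac12,\ \prod_a(1+\mu_a)_+\Big\}.$$
This operator satisfies the hypotheses of (W). For large $i$, $\varphi_i$ is a smooth solution of $\partial_s\varphi=\mathcal F(D^2\varphi)$.

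By (W) and Schauder estimates, on $Q_{1/4}$ the metrics $\tilde\omega_i$ are uniformly equivalent to $\omega_E$ and bounded in every $C^k$. This contradicts (5.1). $\square$

The tensors $\mathrm{Rm}-\mathrm{Rm}^T$ and $\nabla-\nabla'$ are universal algebraic expressions in the Sasakian structure. Hence also $|\nabla^k\mathrm{Rm}|\le C_kr_h^{-2-k}$. From $\Box u=n-R^T$ and elliptic estimates we obtain
$$|\nabla^ku|\le C(k,r)\quad\text{on }\{r_h\ge r\},\qquad t\ge1.\tag{5.2}$$
The derivatives of $\xi$, $\eta$ and $\Phi$ are controlled by the structure equations.

Therefore the convergence on $\mathcal R$ in Theorem B is smooth along a subsequence, and the limit is Sasakian. This proves parts (1)–(3) of Theorem A. The identity $\rho+\sqrt{-1}\partial\bar\partial u=\omega$ passes to the limit.

### 5.3. The soliton equation

It remains to show that $\int|\nabla^T_{\bar a}\nabla^T_{\bar b}u|^2dV\to0$ as $t\to\infty$. Versions of this decay appear in [TZ] and [CCHLW]. We include a proof.

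Let $d\sigma=e^{-u}dV$, and let $\langle\cdot,\cdot\rangle$ denote the inner product of $L^2(\sigma)$. On complex basic functions, the operator
$$Lf=-\Box f+g^{a\bar b}u_af_{\bar b}$$
is self-adjoint with discrete spectrum, and $\langle Lf,f\rangle=\int|\bar\partial f|^2d\sigma$. Its kernel consists of the constants.

Since $\rho+\sqrt{-1}\partial\bar\partial u=\omega$, transverse integration by parts gives Futaki's weighted Bochner identity (compare [FOW]):
$$\int|\nabla^T_{\bar a}\nabla^T_{\bar b}f|^2d\sigma=\langle(L-1)f,Lf\rangle.\tag{5.3}$$
Applied to eigenfunctions, it shows that $L\ge1$ on functions of $\sigma$-mean zero.

Put $\bar u(t)=\int u\,d\sigma$. The evolution equations [He, §5] give
$$\partial_tu=\Box u+u-\bar u,\qquad\partial_t\,d\sigma=-(u-\bar u)\,d\sigma,\qquad(\partial_t-\Box)|\partial u|^2\le|\partial u|^2.$$
Hence
$$G(t):=\bar u'(t)=\int\big(|\partial u|^2-(u-\bar u)^2\big)d\sigma=\langle(L-1)(u-\bar u),u-\bar u\rangle\ge0.$$
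Since $\bar u$ is bounded, $G$ is integrable on $[0,\infty)$. Moreover, (1.1) gives
$$G'\le\int\Box|\partial u|^2\,d\sigma+C=\int|\partial u|^2\big(|\partial u|^2-\Box u\big)d\sigma+C\le C'.$$
A nonnegative integrable function whose derivative is bounded above tends to zero. So $G(t)\to0$.

Let
$$w=(L-1)(u-\bar u)=-\Box u+|\partial u|^2-u+\bar u.$$
This function is real, uniformly bounded and of mean zero. Apply Cauchy–Schwarz to the nonnegative form $L-1$ on mean-zero functions. For every basic Lipschitz function $\zeta$, it gives
$$|\langle w,\zeta\rangle|\le G^{1/2}\,\|\bar\partial\zeta\|_{L^2(\sigma)}.$$

Take $\zeta=\chi w$, where $\chi=\min\{1,(r_h/r-1)_+\}$. The cutoff $\chi$ is basic because $\xi$ is Killing. By (5.2) and Theorem B(1),
$$\int w^2d\sigma=\langle w,\chi w\rangle+\int(1-\chi)w^2d\sigma\le C(r)\,G^{1/2}+Cr^3.$$
Letting $t\to\infty$ and then $r\to0$ shows that $w\to0$ in $L^2(\sigma)$.

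Finally, $Lu$ is uniformly bounded, so (5.3) gives
$$\int|\nabla^T_{\bar a}\nabla^T_{\bar b}u|^2d\sigma=\langle w,Lu\rangle\longrightarrow0.$$
By smooth convergence, $\nabla^T_{\bar a}\nabla^T_{\bar b}u_\infty=0$ on $\mathcal R$. This completes the proof of Theorem A. $\blacksquare$

**Remark.** For the Kähler–Ricci flow on a Fano manifold, (1.1) is Perelman's estimate. Section 5 then applies with $\mathcal D=TM$ and with no passage to a transversal. This proves the original Hamilton–Tian conjecture without using the partial $C^0$ estimate or any structure theory for limits of Ricci flows.

## References

[AC] M. Anderson, J. Cheeger, *$C^\alpha$-compactness for manifolds with Ricci curvature and injectivity radius bounded below*, J. Differential Geom. 35 (1992).

[An] M. Anderson, *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).

[Ba1] R. Bamler, *Convergence of Ricci flows with bounded scalar curvature*, Ann. of Math. 188 (2018).

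[Ba2] R. Bamler, *Entropy and heat kernel bounds on a Ricci flow background*, arXiv:2008.07093.

[BGHZ] C. Brena, N. Gigli, S. Honda, X. Zhu, *Weakly non-collapsed RCD spaces are strongly non-collapsed*, J. Reine Angew. Math. 794 (2023).

[Br] R. Bryant, *Some remarks on $G_2$-structures*, Proc. Gökova Geometry-Topology Conference 2005.

[CCHLW] D.-C. Chang, S.-C. Chang, Y. Han, C. Lin, C.-T. Wu, *Gradient shrinking Sasaki–Ricci solitons on Sasakian manifolds of dimension up to seven*, arXiv:2210.12702.

[CCT] J. Cheeger, T. Colding, G. Tian, *On the singularities of spaces with bounded Ricci curvature*, Geom. Funct. Anal. 12 (2002).

[CHLW] S.-C. Chang, Y. Han, C. Lin, C.-T. Wu, *On the Hamilton–Tian conjecture in a compact transverse Fano Sasakian 5-manifold*, arXiv:2605.20852.

[CJ] T. Collins, A. Jacob, *On the convergence of the Sasaki–Ricci flow*, arXiv:1110.3765.

[CMT] G. Carron, I. Mondello, D. Tewodrose, *Limits of manifolds with a Kato bound on the Ricci curvature*, Geom. Topol. 28 (2024).

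[CN] J. Cheeger, A. Naber, *Regularity of Einstein manifolds and the codimension 4 conjecture*, Ann. of Math. 182 (2015).

[Co] T. Collins, *The transverse entropy functional and the Sasaki–Ricci flow*, Trans. Amer. Math. Soc. 365 (2013); arXiv:1103.5720.

[CW] X. Chen, B. Wang, *Space of Ricci flows (II), Part B: Weak compactness of the flows*, J. Differential Geom. 116 (2020).

[CY] J. Cheeger, S.-T. Yau, *A lower bound for the heat kernel*, Comm. Pure Appl. Math. 34 (1981).

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*.

[DG] G. De Philippis, N. Gigli, *Non-collapsed spaces with Ricci curvature bounded from below*, J. Éc. polytech. Math. 5 (2018).

[DLS] S. Dwivedi, E. Loubeau, H. Sá Earp, *Harmonic flow of Spin(7)-structures*, arXiv:2109.06340.

[EKS] M. Erbar, K. Kuwada, K.-T. Sturm, *On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces*, Invent. Math. 201 (2015).

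[FOW] A. Futaki, H. Ono, G. Wang, *Transverse Kähler geometry of Sasaki manifolds and toric Sasaki–Einstein manifolds*, J. Differential Geom. 83 (2009).

[Fr] T. Friedrich, *Dirac Operators in Riemannian Geometry*, Amer. Math. Soc., 2000.

[Gi] N. Gigli, *The splitting theorem in non-smooth context*, arXiv:1302.5555.

[Gr] A. Grigor'yan, *Gaussian upper bounds for the heat kernel on arbitrary manifolds*, J. Differential Geom. 45 (1997).

[He] W. He, *The Sasaki–Ricci flow and compact Sasaki manifolds of positive transverse holomorphic bisectional curvature*, J. Geom. Anal. 23 (2013); section numbers refer to arXiv:1103.5807.

[HN] H.-J. Hein, A. Naber, *New logarithmic Sobolev inequalities and an $\varepsilon$-regularity theorem for the Ricci flow*, Comm. Pure Appl. Math. 67 (2014).

[LTZ] Y. Li, G. Tian, X. Zhu, *Singular limits of Kähler–Ricci flow on Fano $G$-manifolds*, arXiv:1807.09167.

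[Ni] L. Ni, *The entropy formula for linear heat equation*, J. Geom. Anal. 14 (2004).

[SWZ] K. Smoczyk, G. Wang, Y. Zhang, *The Sasaki–Ricci flow*, Internat. J. Math. 21 (2010).

[TZ] G. Tian, Z. Zhang, *Regularity of Kähler–Ricci flows on Fano manifolds*, Acta Math. 216 (2016).

[TZq] G. Tian, Q. S. Zhang, *Isoperimetric inequality under Kähler Ricci flow*, Amer. J. Math. 136 (2014).

[Wa] Y. Wang, *Small perturbation solutions for parabolic equations*, Indiana Univ. Math. J. 62 (2013); arXiv:1111.5888.

[WZ] F. Wang, X. Zhu, *Tian's partial $C^0$-estimate implies Hamilton–Tian's conjecture*, Adv. Math. 381 (2021).
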